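\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\WP}{\textsf{WP}}
\newcommand{\GWP}{\textsf{GWP}}
\newcommand{\MIX}{\textsf{MIX}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The word problem of $\Z^2$ is not indexed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the word problem of $\Z^2$ is not an indexed language. It
follows that the language $\MIX$, of words in which three letters occur
equally often, is not indexed, as Marsh conjectured in 1985. The proof extends
to all groups of first Betti number at least $2$ that map onto $\Z$ with
finitely generated kernel.

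We deduce that a virtually polycyclic group, or the fundamental group of a
closed $3$-manifold, has indexed word problem only if it is virtually free. We
also show that, in a non-hyperbolic group that is hyperbolic relative to
virtually abelian subgroups, the generalised word problem for a proper
parabolic subgroup is never indexed.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $G$ be a group with a finite generating set $X=X^{-1}$, and let $H\le G$.
We write $\WP(G,X)$ for the set of words over $X$ that represent the identity,
and $\GWP(G,H,X)$ for the set of those that represent elements of $H$. By the
theorem of Muller and Schupp \cite{MS}, $\WP(G,X)$ is context-free precisely
when $G$ is virtually free. It is a long-standing question whether any further
groups appear when context-free languages are replaced by the \emph{indexed}
languages of Aho \cite{Aho}. Indexed languages are closed under inverse
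homomorphism \cite{Aho}. So the property of having indexed word problem passes
to finitely generated subgroups and does not depend on $X$, which we shall
usually leave out of the notation.

The question motivated Gilman's shrinking lemma \cite{Gilman}, and Gilman and
Shapiro \cite{GS} answered it negatively for accessible groups and a
restricted kind of deterministic nested stack automaton. More recently Bishop,
Elder, Evetts, Gallot and Levine \cite{BEEGL} proved that $\WP(\Z)$ does not
lie in the smaller class of EDT0L languages. For arbitrary indexed grammars
the question is recorded as open in \cite{GKS,Yuyama}, and its best-known
unresolved instance has been $G=\Z^2$. Our first result settles that instance.
Let $\MIX$ be the set of words over $\{a,b,c\}$ in which the three letters
occur equally often.

\begin{theorem}
\label{thm:Z2}
Neither $\WP(\Z^2)$ nor $\MIX$ is an indexed language. Consequently no
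finitely generated group that contains $\Z^2$ has indexed word problem.
\end{theorem}

The language $\MIX$ was introduced into mathematical linguistics by Bach
\cite{Bach}, and Marsh \cite{Marsh} conjectured that it is not indexed. Salvati
\cite{Salvati} proved that it is a $2$-multiple context-free language. In the
other direction, Kanazawa and Salvati \cite{KS} proved that it is not a
tree-adjoining language, and conjectured that it is not a well-nested multiple
context-free language; see Yuyama \cite{Yuyama} for recent work on that
conjecture. Tree-adjoining and well-nested multiple context-free languages are
indexed, so Theorem~\ref{thm:Z2} implies both of these statements.

We obtain Theorem~\ref{thm:Z2} as a special case of a result that also applies
to many hyperbolic groups.

\begin{theorem}
\label{thm:general}
Let $G$ be a finitely generated group. Suppose that $G$ has a finitely
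generated subgroup $U$ and an element $t$ with $t^{-1}Ut\le U$, and that there
is a homomorphism from $\langle U,t\rangle$ onto $\Z^2$ under which the image
of $U$ is infinite cyclic. Then $\WP(G)$ is not indexed.
\end{theorem}

The hypothesis holds whenever $G$ has first Betti number at least $2$ and maps
onto $\Z$ with finitely generated kernel. This allows us to answer the
question completely for two familiar classes of groups.

\begin{theorem}
\label{thm:classes}
Let $G$ be a virtually polycyclic group or the fundamental group of a closed
$3$-manifold. Then $\WP(G)$ is indexed if and only if $G$ is virtually free.
\end{theorem}

We do not answer the question for all groups. In particular, our results do
not apply to the fundamental groups of closed hyperbolic surfaces.

Ciobanu, Holt and Rees \cite[Theorem 1.1]{CHR} proved that $\GWP(G,H)$ is a
real-time language when $G$ is hyperbolic relative to virtually abelian
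subgroups and $H$ is one of them. Our last result shows that such languages
are seldom indexed.

\begin{theorem}
\label{thm:gwp}
Let $G$ be a finitely generated group that is not hyperbolic, but is
hyperbolic relative to a set of virtually abelian subgroups. If $H\ne G$ is
one of these subgroups, then $\GWP(G,H)$ is not indexed.
\end{theorem}

Our starting point is the argument, due to Muller and Schupp, that is used in
\cite[Section 8]{CHR} to study context-free generalised word problems. There a
word in the language is viewed as a loop, the variables in its derivation give
chords that triangulate the loop, and a loop is then found that has no such
triangulation. For a context-free grammar all of the chords are short. For an
indexed grammar they can be long, but only boundedly many different chords
belong to any one stack, and these satisfy approximate additive relations. We
construct a loop in the plane for which the relations force arbitrarily many
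different chords to share a stack. The idea of cutting a derivation tree where
a given index is pushed and popped goes back to \cite{Hayashi,Gilman}, and
words with many nested scales are used to obtain a lower bound in
\cite{BEEGL}. We do not use the results of those papers.

In Section~\ref{sec:grammars} we recall indexed grammars and prove a
replacement lemma. In Section~\ref{sec:dissections} we show that a derivation
gives rise to a \emph{dissection} of a plane curve, and we state our main
geometric result, Proposition~\ref{prop:polygon}. The four theorems are deduced
from it in Sections~\ref{sec:main} and~\ref{sec:consequences}. The remaining
two sections, which involve neither groups nor grammars, contain its proof:
Section~\ref{sec:motions} deals with a single scale, and
Section~\ref{sec:polygon} combines the scales.

\section{Indexed grammars}
\label{sec:grammars}

An indexed grammar over $X$ has a finite set $V$ of \emph{variables}, among
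them a start variable $S$, and a finite set $F$ of \emph{indices}. A
\emph{term} is an expression $A\sigma$ with $A\in V$ and $\sigma\in F^*$. We
call $\sigma$ its \emph{stack}, and write the top of the stack on the left.
Every indexed language is generated by a grammar with finitely many
productions, each of one of the forms
\[
A\to BC,\qquad A\to Bf,\qquad Af\to B,\qquad A\to x,
\]
where $A,B,C\in V$, $f\in F$, and $x$ is a letter of $X$ or the empty word
\cite{Aho}. For every $\sigma\in F^*$, these allow the respective replacements
\[
A\sigma\Rightarrow (B\sigma)(C\sigma),\qquad
A\sigma\Rightarrow Bf\sigma,\qquad
Af\sigma\Rightarrow B\sigma,\qquad
A\sigma\Rightarrow x .
\]
The second is a \emph{push} and the third is a \emph{pop}. The language of the
grammar consists of the words over $X$ that can be derived from $S$ with empty
stack. Note that a derivation remains valid if the same word $\sigma$ is
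appended to the stack of every term in it.

For the rest of this section, we fix such a grammar whose language is
$\WP(G,X)$. We call a term \emph{useful} if it labels a node in the derivation
tree of some word of the language. The words over $X$ that can be derived from
a useful term $\xi$ can be substituted for one another in such a tree, and so
they all represent the same element of $G$. Given a homomorphism
$\pi:G\to\R^2$, we denote the image of this element by $v(\xi)$. We use the
Euclidean norm on $\R^2$.

Let $\mathcal S$ be the finite set of terms whose stacks have length at most
$1$.

\begin{lemma}
\label{lem:replace}
For each $N\ge0$ there is a constant $\ell(N)$, depending only on $N$ and the
grammar, with the following property. Let $\pi:G\to\R^2$ be a homomorphism
with $|\pi(x)|\le\theta$ for all $x\in X$. Suppose that
$\xi\Rightarrow^*\alpha$, where $\xi\in\mathcal S$ and
$\alpha\in(X\cup\mathcal S)^*$. Let $\sigma\in F^*$ be such that $\xi\sigma$ is
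useful and $\xi'\sigma$ is useful for every term $\xi'$ in $\alpha$. Suppose
that $\mathcal K\subseteq\mathcal S$, that $\xi_1,\dots,\xi_r$ are the
occurrences in $\alpha$ of members of $\mathcal K$, where $r\le N$, and that
$|v(\xi'\sigma)|\le\theta$ for all other terms $\xi'$ in $\alpha$. Then
\[
\Bigl|v(\xi\sigma)-\sum_{h=1}^r v(\xi_h\sigma)\Bigr|\le \ell(N)\,\theta .
\]
\end{lemma}

\begin{proof}
Define the \emph{profile} of $(\xi,\alpha,\mathcal K)$ to consist of $\xi$,
$\mathcal K$, the set of terms that occur in $\alpha$, and the number of
occurrences in $\alpha$ of each member of $\mathcal K$. There are only
finitely many profiles with $r\le N$. For each one that arises, fix a
derivation $\xi\Rightarrow^*\alpha_0$ with that profile, and let $\ell(N)$ be
an upper bound on the lengths of these strings $\alpha_0$.

In the situation of the lemma, take the string $\alpha_0$ with the same
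profile as $\alpha$, and append $\sigma$ to all stacks in its derivation. The
resulting terms of $\alpha_0$ are useful, and so the derivation can be
continued to a word over $X$. Hence $v(\xi\sigma)$ is the sum of the vectors
$\pi(x)$ and $v(\xi'\sigma)$ over the letters $x$ and terms $\xi'$ of
$\alpha_0$. The members of $\mathcal K$ contribute $\sum_h v(\xi_h\sigma)$, and
there are at most $\ell(N)$ other summands, each of norm at most $\theta$.
\end{proof}

\section{Dissections of curves}
\label{sec:dissections}

Let $\T=\R/\Z$. A \emph{curve} is a continuous map $\gamma:\T\to\R^2$, and
$\|\cdot\|$ denotes the supremum norm on curves. A \emph{polygon} is a curve
$P$ together with a subdivision of $\T$, by finitely many \emph{vertices},
into closed \emph{edges} on each of which $P$ has constant velocity. Polygons
may cross themselves.

An \emph{arc} is a subset $I=[s,s']$ of $\T$ with $0<s'-s<1$, and its
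\emph{length} is $s'-s$. Its \emph{chord} with respect to $\gamma$ is the
vector $\gamma(I):=\gamma(s')-\gamma(s)$, and its \emph{span} is
$|\gamma(I)|$.

Let $K\in\N$, $\Phi:\N\to\N$ and $\omega>0$. A
\emph{$(K,\Phi,\omega)$-dissection} of $\gamma$ is a sequence
$\D_0,\dots,\D_n$, where each $\D_j$ is a finite set of arcs with disjoint
interiors, satisfying the conditions below. We refer to $j$ as \emph{time},
and to the passage from $j$ to $j+1$ as a \emph{step}. The \emph{children} of
$I\in\D_j$ are the arcs of $\D_{j+1}$ contained in $I$.
\begin{enumerate}
\item[(D0)] Every arc of $\D_{j+1}$ is a child of an arc of $\D_j$. Some arc
of $\D_0$ has length in $[1/3,2/3]$, and $\D_n=\emptyset$.
\item[(D1)] The arcs of each $\D_j$ have at most $K$ different chords.
\item[(D2)] If $\theta\ge\omega$ and at most $N$ arcs of $\D_j$ have span at
least $\theta$, then the sum of the chords of those arcs has norm at most
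$\Phi(N)\theta$.
\item[(D3)] If $\theta\ge\omega$ and at most $N$ children of $I\in\D_j$ have
span at least $\theta$, then the sum of the chords of those children is within
$\Phi(N)\theta$ of $\gamma(I)$.
\end{enumerate}
These conditions become weaker as $\omega$ increases.

\begin{proposition}
\label{prop:dissection}
Suppose that $\WP(G,X)$ is indexed. Then there exist $K$ and $\Phi$ with the
following property. Let $\pi:G\to\R^2$ be a homomorphism with
$|\pi(x)|\le\omega$ for all $x\in X$, let $x_1\cdots x_m\in\WP(G,X)$, and let
$0=s_0<s_1<\dots<s_m=1$ with $s_i-s_{i-1}\le1/3$ for all $i$. If $\gamma$ is a
curve with $\gamma(s_i)=\gamma(0)+\pi(x_1\cdots x_i)$ for all $i$, then
$\gamma$ has a $(K,\Phi,\omega)$-dissection.
\end{proposition}

\begin{proof}
Take a grammar as in Section~\ref{sec:grammars}, and put $K=|V|+1$. Choose
$\Phi$ with $\Phi(N)\ge\ell(N+1)+1$. Fix a derivation tree for
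$x_1\cdots x_m$. Each node $y$ that is labelled by a term $\xi$ derives a
subword $x_{i+1}\cdots x_{i'}$, and so determines an interval
$[s_i,s_{i'}]$, possibly a single point. We have
$\gamma(s_{i'})-\gamma(s_i)=v(\xi)$, and we also denote this vector by $v(y)$.

Let $y_0$ be a lowest node whose interval has length greater than $2/3$. The
production at $y_0$ must have the form $A\to BC$, and the interval of one of
its two children has length in $[1/3,2/3]$. Let $f_1\cdots f_p$ be the stack
at $y_0$, and put $\sigma_j=f_{j+1}\cdots f_p$ for $0\le j\le p$.

We define subtrees $T_0\subseteq\dots\subseteq T_p$. The tree $T_0$ consists
of $y_0$ and its two children. For $1\le j\le p$, consider the nodes whose
stacks are longer than $\sigma_j$. Take the connected component of this set
that contains $y_0$, and add all adjacent nodes to obtain $T_j$. One of the
added nodes is the root $y_j$ of $T_j$, at which $f_j$ is pushed. The others
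are the leaves of $T_j$, and each of these is either terminal or the result of
popping $f_j$. So, for $0\le j\le p$, all stacks in $T_j$ end in $\sigma_j$,
and the root and the non-terminal leaves have stack exactly $\sigma_j$.
Deleting $\sigma_j$ from all stacks turns $T_j$ into a derivation, from a
variable, of a string over $X\cup V$.

Let $\D_j$ consist of the intervals of the non-terminal leaves of $T_j$, which
we call \emph{inner}, together with the closure in $\T$ of the complement of
the interval of $y_j$, which we call \emph{outer}. We omit any that have
length $0$. The outer arc has chord $-v(y_j)$. Put $n=p+1$ and
$\D_n=\emptyset$.

For $j<p$, a leaf of $T_{j+1}$ with a non-terminal label either lies below a
leaf of $T_j$, or does not lie below $y_j$. In the first case its interval is
contained in the interval of that leaf. In the second case it is contained in
the outer arc at time $j$, as is the outer arc at time $j+1$. This gives (D0).
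The chords of the inner arcs at time $j$ have the form $v(B\sigma_j)$ with
$B\in V$, and this gives (D1).

For (D2), apply Lemma~\ref{lem:replace} to $T_j$ with $\sigma=\sigma_j$,
taking $\mathcal K$ to be the set of variables $B$ at its leaves for which
$|v(B\sigma_j)|\ge\theta$. We find that $v(y_j)$ is within
$\ell(N+1)\theta$ of the sum of the chords of the inner arcs of span at least
$\theta$. The outer arc has chord $-v(y_j)$, and leaving it out when its span
is less than $\theta$ costs at most a further $\theta$.

For (D3), suppose first that $j<p$. We use Lemma~\ref{lem:replace} with
$\sigma=\sigma_{j+1}$, and with $\mathcal K$ defined in the same way from
$T_{j+1}$. If $I$ is inner, then we apply it to the part of $T_{j+1}$ that
descends from the corresponding leaf of $T_j$, and (D3) is immediate. If $I$
is outer, then we apply it to the tree obtained from $T_{j+1}$ by deleting the
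proper descendants of $y_j$. Here $y_j$ becomes a leaf. It is the only leaf
with a non-empty stack once $\sigma_{j+1}$ has been deleted, and we add its
label to $\mathcal K$. We obtain
\[
|v(y_{j+1})-v(y_j)-\Sigma|\le\ell(N+1)\theta,
\]
where $\Sigma$ is the sum of the chords of the inner children of $I$ of span
at least $\theta$. Since $I$ has chord $-v(y_j)$ and its outer child has chord
$-v(y_{j+1})$, (D3) follows as before.

Finally, if $j=p$, then $\gamma(I)=\pm v(A)$ for a useful term $A$ with empty
stack. Applying the lemma to a derivation of a word over $X$ from $A$ gives
$|\gamma(I)|\le\ell(N+1)\theta$, as required.
\end{proof}

Our main geometric result is the following. It will be proved in
Sections~\ref{sec:motions} and~\ref{sec:polygon}.

\begin{proposition}
\label{prop:polygon}
For all $K$ and $\Phi$ there exist a polygon $P$ and $\omega>0$ such that no
curve $\gamma$ with $\|\gamma-P\|\le\omega$ has a
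$(K,\Phi,\omega)$-dissection.
\end{proposition}

\section{The proofs of Theorems \ref{thm:Z2} and \ref{thm:general}}
\label{sec:main}

We begin with Theorem~\ref{thm:general}. By passing to a subgroup, we may
assume that $G=\langle U,t\rangle$. Let $X=Y\cup\{t,t^{-1}\}$, where
$Y=Y^{-1}$ is a finite generating set of $U$. Choose $a\in U$ whose image in
$\Z^2$ generates the image of $U$. The images of $a$ and $t$ generate $\Z^2$,
and hence form a basis. So there are homomorphisms $\phi_1,\phi_2:G\to\Z$ with
\[
\phi_1(a)=\phi_2(t)=1,\qquad \phi_1(t)=0,\qquad \phi_2(U)=0 .
\]

Suppose that $\WP(G,X)$ is indexed. Take $K,\Phi$ from
Proposition~\ref{prop:dissection}, and then $P,\omega$ from
Proposition~\ref{prop:polygon}. Translating a curve does not affect its
chords, so we may assume that all points of $P$ have second coordinate at
least $1$.

For a large integer $M$, round each of the points $P(i/M)$ to a nearest point
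of the grid $M^{-1}\Z^2$, and join consecutive points by non-empty grid paths
of bounded combinatorial length. This gives a polygon $R$ in the upper
half-plane, each edge of which traces one grid segment and has length at most
$1/M$ in $\T$, such that $\|R-P\|=O(1/M)$. Fix
$M\ge\max\{3,6/\omega\}$ for which $\|R-P\|\le\omega/2$.

For each of the finitely many heights $k/M$ that $R$ visits, we have $k\ge0$,
and so we can choose a word $w_k$ over $Y$ that represents $t^{-k}at^k$.
Choose an integer $q$ with $q\ge|w_k|\,|\phi_1(y)|$ for all of these $k$ and
all $y\in Y$. Define
\[
\pi(g)=\Bigl(\frac{\phi_1(g)}{qM},\frac{\phi_2(g)}{M}\Bigr),
\]
so that $|\pi(x)|\le1/M\le\omega$ for all $x\in X$.

Now form a word $w$ by following $R$ once round. We write $t$ or $t^{-1}$ for
each upward or downward segment, and $w_k^{q}$ or $w_k^{-q}$ for each
rightward or leftward segment at height $k/M$. Associate the element
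$a^{qi}t^k$ with the grid point $(i/M,k/M)$. Since
$a^{qi}t^kw_k^q=_Ga^{q(i+1)}t^k$, right multiplication by the word written for
a segment takes the element at its start to the element at its end. As $R$ is
closed, $w\in\WP(G,X)$.

Divide each edge of $R$ equally among the letters written for it, and let
$s_0<\dots<s_m$ be the resulting points. Let $\gamma$ be the polygon with
these vertices for which $\gamma(s_i)=R(0)+\pi(x_1\cdots x_i)$, where
$w=x_1\cdots x_m$. Then $\gamma$ agrees with $R$ at the vertices of $R$. By the
choice of $q$, on each edge of $R$ it stays within $2/M$ of the initial point
of that edge. Hence $\|\gamma-R\|\le3/M$, and so $\|\gamma-P\|\le\omega$.
Proposition~\ref{prop:dissection} says that $\gamma$ has a
$(K,\Phi,\omega)$-dissection, and Proposition~\ref{prop:polygon} says that it
does not. This contradiction proves Theorem~\ref{thm:general}.

For Theorem~\ref{thm:Z2}, apply Theorem~\ref{thm:general} to
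$\Z^2=\langle a,b\rangle$, with $U=\langle a\rangle$ and $t=b$. The language
$\WP(\Z^2,\{a^{\pm1},b^{\pm1}\})$ is the inverse image of $\MIX$ under the
monoid homomorphism
\[
a\mapsto a,\qquad b\mapsto b,\qquad a^{-1}\mapsto bc,\qquad b^{-1}\mapsto ac,
\]
and so $\MIX$ is not indexed either. The last assertion follows by passing to
subgroups.

\section{The proofs of Theorems \ref{thm:classes} and \ref{thm:gwp}}
\label{sec:consequences}

Finitely generated virtually free groups have context-free, and hence indexed,
word problem. So in Theorem~\ref{thm:classes} we may assume that $G$ is not
virtually free, and we are free to replace it by a subgroup of finite index.

Suppose first that $G$ is polycyclic. Being infinite, it has a non-trivial
free abelian normal subgroup $A$. If $A$ is cyclic, then its centraliser $C$
has index at most $2$ in $G$. The polycyclic group $C/A$ is infinite, because
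$G$ is not virtually cyclic, and so it has an element of infinite order. Hence
$G$ contains $\Z^2$ whether or not $A$ is cyclic, and Theorem~\ref{thm:Z2}
applies.

Suppose next that $G$ is the fundamental group of a closed $3$-manifold, which
we may take to be orientable. As $G$ is not virtually free, some summand in
the prime decomposition is irreducible with infinite fundamental group. By
geometrisation (see \cite{AFW}), either that group contains $\Z^2$, and we are
done, or the summand is hyperbolic. By \cite[Theorem 9.2]{Agol}, a closed
hyperbolic $3$-manifold has a finite cover that fibres over the circle, and
its fundamental group has a subgroup of finite index that maps onto a
non-abelian free group. Passing to a common finite cover, we obtain a subgroup
$U\rtimes\langle t\rangle$ of $G$ of first Betti number at least $2$, in which
$U$ is finitely generated and $t$ has infinite order. This subgroup has a
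homomorphism to $\Z$ that kills $t$ and maps $U$ onto $\Z$. Together with the
projection to $\langle t\rangle$, it gives the homomorphism required in
Theorem~\ref{thm:general}. This completes the proof of
Theorem~\ref{thm:classes}.

Now let $G$ and $H$ be as in Theorem~\ref{thm:gwp}. We use three facts from
\cite[Chapter 2]{Osin}: the parabolic subgroups are finitely generated; if they
are all hyperbolic then so is $G$; and $H\cap H_1^g$ is finite for a parabolic
subgroup $H_1$, unless $H_1=H$ and $g\in H$. By the first two, some parabolic
subgroup contains $\Z^2$. By the third, and since $H\ne G$, some conjugate $A$
of this copy of $\Z^2$ satisfies $A\cap H=1$. Writing the generators of $A$ as
words over $X$ then expresses $\WP(A)$ as the inverse image of $\GWP(G,H,X)$
under a monoid homomorphism. So Theorem~\ref{thm:gwp} follows from
Theorem~\ref{thm:Z2}.

\section{Motions along polygons}
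\label{sec:motions}

If a dissection has boundedly many long arcs and all of its other arcs have
very small span, then (D2) and (D3) say that the chords of the long arcs sum
to nearly zero and change very little at each step. In this section we modify
a polygon so that, under these constraints, the chords can hardly change at
all.

An edge of a polygon with velocity $p=(p_1,p_2)$ is \emph{rightward} if
$p_1>0$ and \emph{leftward} if $p_1<0$, and in either case its \emph{slope} is
$p_2/p_1$. We call a polygon \emph{admissible} if every edge is rightward or
leftward, every edge has speed $|p|<2$, and no rightward edge has the same
slope as a leftward edge. For polygons $P$ and $Q$, we define
\[
d(P,Q)=\|P-Q\|+\int_\T|\dot P-\dot Q| .
\]
This satisfies the triangle inequality, and for any finite set of arcs $I$
with disjoint interiors we have
\begin{equation}
\label{eq:variation}
\sum_I|P(I)-Q(I)|\le d(P,Q).
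\end{equation}

Let $N\ge1$ and $\varepsilon>0$. An \emph{$(N,\varepsilon)$-motion along $Q$}
consists of $r\le N$ sequences of arcs $I_1(j),\dots,I_r(j)$, indexed by the
times $j$ in a finite interval of integers, such that
$I_h(j+1)\subseteq I_h(j)$ and
\begin{enumerate}
\item[(M1)] $|Q(I_h(j))-Q(I_h(j+1))|\le\varepsilon$ for every $h$ and every
step;
\item[(M2)] $|Q(I_1(j))+\dots+Q(I_r(j))|\le\varepsilon$ for every $j$.
\end{enumerate}
By \eqref{eq:variation}, this is also an
$(N,\varepsilon+2Nd(P,Q))$-motion along any polygon $P$.

\begin{proposition}
\label{prop:rigid}
Let $Q$ be an admissible polygon, and let $N\ge1$ and $\delta,\tau>0$. Then
there exist an admissible polygon $Q^*$ with $d(Q,Q^*)<\tau$, and
$\varepsilon>0$, such that every $(N,\varepsilon)$-motion along $Q^*$, with
first time $a$ and last time $b$, satisfies
\[
|Q^*(I_h(a))-Q^*(I_h(b))|<\delta\qquad(1\le h\le r).
\]
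\end{proposition}

We need some terminology for the proof. The two endpoints of $I_h(j)$,
regarded as functions of $j$, are called \emph{cursors}, and each is the
\emph{partner} of the other. There are at most $2N$ cursors, and each moves
monotonically and less than once round $\T$. The distance that a cursor
\emph{travels} is measured in $\T$.

A \emph{$Q$-window} is an interval of times together with, for each cursor, an
edge of $Q$ that contains all of its positions during that interval. Within a
window, we transfer the terms leftward, rightward, slope and velocity from
edges to cursors. If the two ends $x,y$ of $I_h$ have velocities $p(x),p(y)$
and travel distances $m(x),m(y)$ in a $Q$-window $[a,b]$, then
\begin{equation}
\label{eq:window}
Q(I_h(a))-Q(I_h(b))=m(x)p(x)+m(y)p(y).
\end{equation}

Suppose that $Q$ has $E$ edges, and put $J=2NE$. Each cursor changes edge at
most $E$ times, and so any interval of times can be cut into $Q$-windows by
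removing at most $J$ steps. The triangle inequality now gives the following.
\begin{quote}
$(*)$ If a real-valued or vector-valued function of time changes by at least
$\Delta$ between the ends of an interval, and by at most $\Delta/(2J)$ at each
step, then it changes by at least $\Delta/(2J+2)$ between the ends of some
$Q$-window in that interval.
\end{quote}
When the interval is already a window for a polygon whose edges are unions of
edges of $Q$, we always choose the new edge of each cursor inside its old one.

The idea of the proof is to insert very short rightward edges into the
leftward edges. A leftward cursor that makes progress has to cross them, and
by looking only at the times when it is doing so, we make it rightward. The
difficulty is that a cursor might jump over a short edge, with its partner
moving in the same step so that the chord is preserved. The next lemma
identifies the only situation in which this can obstruct us.

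\begin{lemma}
\label{lem:teeth}
Let $Q$ be an admissible polygon, and let $N\ge1$ and $\delta,\tau>0$. Then
there exist an admissible polygon $Q'$ with $d(Q,Q')<\tau$, and
$\delta',\varepsilon'>0$, with the following property. For any
$(N,\varepsilon')$-motion along $Q'$, each $Q$-window in which a leftward
cursor $x$ travels at least $\delta$ contains a $Q'$-window in which $x$
travels at least $\delta'$, all cursors that were rightward remain rightward,
and either
\begin{enumerate}
\item[\rm(a)] $x$ is rightward; or
\item[\rm(b)] in both windows, $x$ is leftward and its partner is rightward
with smaller slope than $x$.
\end{enumerate}
The same holds with `greater' in place of `smaller'.
\end{lemma}

\begin{proof}
The second version follows from the first by reflection in the horizontal
axis, so we prove the first. Choose $u=(u_1,1)$ with $0<u_1<1$, whose slope
exceeds the slopes of all edges of $Q$. For the velocity $p$ of a leftward
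edge of $Q$ and $0<\kappa<1$, put
\[
p^\kappa=(p-\kappa u)/(1-\kappa).
\]
We take $\kappa$ so small that each $p^\kappa$ is leftward, has norm less than
$2$, and has smaller slope than $u$, and that its slope lies on the same side
as that of $p$ of the slope of each rightward edge of $Q$.

Divide each leftward edge of $Q$ into equal \emph{periods} of length at most
$\delta/2$. On each period, let $Q'$ have velocity $u$ for the first
proportion $\kappa$ of the period, which we call a \emph{tooth}, and velocity
$p^\kappa$ for the rest. We let $Q'$ agree with $Q$ at the ends of the periods
and on the rightward edges of $Q$, which are not subdivided. Then $Q'$ is
admissible and $d(Q,Q')\le12\kappa$.

For each leftward velocity $p$ and rightward velocity $q$ of $Q$, there is a
linear functional $\chi$ of norm $1$ with $\chi(q)=0$ and $\chi(p)>0$, because
their slopes differ. Let $\beta_1>0$ be the least of these numbers $\chi(p)$.
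We fix $\kappa$ so that, in addition,
$12\kappa<\min\{\tau,\beta_1\delta/2\}$. Let $\lambda$ be the least length of a
tooth, and let $J$ be the constant in $(*)$ for $Q'$.

Consider a $Q$-window as in the statement. Let $x$ be an end of $I_h$ with
velocity $p$, and let its partner $y$ have velocity $q$. Rightward cursors
will remain rightward, since their edges are unchanged.

Suppose first that $y$ is leftward, or is rightward with greater slope than
$x$. On the edges of $Q$ that contain $x$ and $y$, the polygon $Q'$ has
velocities $u,p^\kappa,q^\kappa$ in the former case and $u,p^\kappa,q$ in the
latter. In either case there is a number $s$ that is greater than the slopes
of the leftward vectors in the list, and less than the slopes of the rightward
ones. The functional $(z_1,z_2)\mapsto z_2-sz_1$ is then positive on the whole
list. There are only finitely many lists. So there is $\beta_2>0$, depending
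only on $Q$ and $Q'$, such that some functional $\psi$ of norm $1$ is at least
$\beta_2$ on every vector in the list.

At each step of the window, $Q'(I_h(j))-Q'(I_h(j+1))$ is the sum of the
$Q'$-chords of the arcs swept out by $x$ and $y$. Applying $\psi$ and using
(M1), we see that $x$ travels at most $\varepsilon'/\beta_2$ in that step. We
require that $\varepsilon'/\beta_2\le\lambda/(4J)$. Since $x$ travels at least
$\delta$ along one edge of $Q$, it passes over a whole tooth. The times at
which it lies in this tooth form an interval, during which it travels at least
$\lambda-2\varepsilon'/\beta_2\ge\lambda/2$. By $(*)$, that interval contains a
$Q'$-window in which $x$ travels at least $\lambda/(4J+4)$ along the tooth. So
(a) holds.

Suppose instead that $y$ is rightward with smaller slope than $x$, and take
$\chi$ as above. The motion of $y$ has no effect on $\chi(Q'(I_h))$. So, by
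\eqref{eq:variation}, this quantity changes over the window by at least
$\beta_1\delta-d(Q,Q')\ge\beta_1\delta/2$. By (M1) it changes by at most
$\varepsilon'$ at each step, and we require that
$\varepsilon'\le\beta_1\delta/(4J)$. By $(*)$, it changes by at least
$\beta_1\delta/(4J+4)$ over some $Q'$-window. All speeds are less than $2$, so
$x$ travels at least $\beta_1\delta/(8J+8)$ in that window. There, either $x$
is on a tooth and (a) holds, or $x$ has velocity $p^\kappa$ and (b) holds.

The lemma follows with
$\delta'=\min\{\lambda/(4J+4),\,\beta_1\delta/(8J+8)\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
We define admissible polygons $Q_i$ and positive numbers
$\delta_i,\varepsilon_i$ for $0\le i\le m:=4N+2$. Let $Q_0=Q$, let $J$ be the
constant in $(*)$ for $Q$, and put $\delta_0=\delta/(16J+16)$ and
$\varepsilon_0=\delta/(4J)$.

Given $Q_i$ with $i<m$, let $c_i$ be the least value of $|p_1|$ over its
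velocities $p$. Decrease $\varepsilon_i$ if necessary so that
$\varepsilon_i\le c_i\delta_i/4$, and put $\delta_i^*=c_i\delta_i/(8N)$, which
is less than $\delta_i$. Apply Lemma~\ref{lem:teeth} to $Q_i$ and
$\delta_i^*$, using `smaller' when $i$ is even and `greater' when $i$ is odd,
to obtain $Q_{i+1},\delta_{i+1},\varepsilon_{i+1}$. Each polygon can be chosen
arbitrarily close to its predecessor. So we can arrange that $Q^*:=Q_m$
satisfies $d(Q,Q^*)<\min\{\tau,\delta/4\}$ and
$4Nd(Q_i,Q^*)\le\varepsilon_i$ for all $i$. Put
$\varepsilon=\min_i\varepsilon_i/2$. Then an $(N,\varepsilon)$-motion along
$Q^*$ is an $(N,\varepsilon_i)$-motion along each $Q_i$.

Suppose that $Q^*(I_h)$ changes by at least $\delta$ in such a motion. Then
$Q_0(I_h)$ changes by at least $\delta/2$. By $(*)$ and \eqref{eq:window},
there is a $Q_0$-window in which some cursor travels at least $\delta_0$.

Assume inductively that $i<m$ and that we have a $Q_i$-window in which some
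cursor travels at least $\delta_i$. We claim that some leftward cursor travels
at least $\delta_i^*$ in it. This is clear if the given cursor is leftward, so
suppose that it is rightward. Applying (M2) at both ends of the window, and
using \eqref{eq:window}, we have
\[
\Bigl|\sum_x m(x)p(x)\Bigr|\le2\varepsilon_i\le c_i\delta_i/2 ,
\]
where the sum is over all cursors. The rightward cursors contribute at least
$c_i\delta_i$ to the first coordinate of this sum. So the leftward cursors,
whose speeds are less than $2$, travel a total distance of at least
$c_i\delta_i/4$. There are at most $2N$ of them, and the claim follows.

Apply Lemma~\ref{lem:teeth} to such a leftward cursor $x$, to obtain a
$Q_{i+1}$-window in which $x$ travels at least $\delta_{i+1}$. If the previous
application ended in alternative (b), then we choose the same cursor $x$ as
before; this is possible because it is still leftward and travels at least
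$\delta_i>\delta_i^*$. With this convention, (b) cannot occur twice in
succession, since the two versions of (b) impose opposite inequalities on the
slopes in the intermediate window. So (a) occurs at least $2N+1$ times. Each
time, a leftward cursor becomes rightward and then remains so. This is
impossible, as there are at most $2N$ cursors.
\end{proof}

\section{The proof of Proposition \ref{prop:polygon}}
\label{sec:polygon}

Fix $K\ge1$ and $\Phi$. We construct $P$ by alternating two kinds of
perturbation. The first ensures that, at any one time, the arcs of small span
have small total span. The second, which comes from
Proposition~\ref{prop:rigid}, ensures that a dissection can make progress only
by creating arcs of an intermediate size. Together they will force $K+1$
different spans to be present at once.

\begin{lemma}
\label{lem:sparse}
Let $Q_0$ be an admissible polygon, and let $\eta,\tau>0$. Then there exist an
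admissible polygon $Q$ with $d(Q_0,Q)<\tau$, and $\zeta>0$, such that the
following holds for all sufficiently small $\mu>0$. Let $P$ be a polygon with
$d(P,Q)<\zeta$, and let $\mathcal I$ be a finite set of arcs with disjoint
interiors. If $v:\mathcal I\to\R^2$ takes at most $K$ values, and
\[
|v(I)|\le3\mu,\qquad |v(I)-P(I)|\le\zeta|v(I)|\qquad(I\in\mathcal I),
\]
then $\sum_{I\in\mathcal I}|v(I)|\le\eta$.
\end{lemma}

\begin{proof}
Subdivide the edges of $Q_0$, and perturb the images of the vertices slightly
and generically. We obtain an admissible polygon $Q$, as close to $Q_0$ as we
wish, in which no two edges have parallel velocities and the image of each
edge has Euclidean length at most $\eta/(8K)$. Choose $0<\alpha\le1/2$ such
that each non-zero vector $z$ is at distance less than $\alpha|z|$ from at
most one of the lines spanned by the velocities of $Q$. Put
$\zeta=\min\{\alpha/2,\alpha\eta/8\}$, and suppose that $3\mu E\le\eta/4$,
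where $E$ is the number of edges of $Q$.

At most $E$ arcs of $\mathcal I$ have a vertex of $Q$ in their interior, and
these contribute at most $\eta/4$ to the sum. Each remaining arc lies in an
edge of $Q$.

Consider those remaining arcs for which $|v(I)-Q(I)|<\alpha|v(I)|$. For each
of the values of $v$, they all lie in a single edge, by the choice of
$\alpha$. They also satisfy $|v(I)|\le2|Q(I)|$. So they contribute at most
$2K\cdot\eta/(8K)=\eta/4$.

For all other arcs we have
$|P(I)-Q(I)|\ge(\alpha-\zeta)|v(I)|\ge\alpha|v(I)|/2$. By
\eqref{eq:variation}, they contribute at most $2\zeta/\alpha\le\eta/4$.
\end{proof}

Given $\mu>0$, we call an arc \emph{$\mu$-long} if its length is at least
$\mu$, and \emph{$\mu$-short} otherwise.

\begin{lemma}
\label{lem:long}
Let $Q$ be an admissible polygon, and let $\mu,\delta,\tau>0$. Then there
exist an admissible polygon $Q^*$ with $d(Q,Q^*)<\tau$, and $\nu>0$, with the
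following property. Let $(\D_j)$ be a $(K,\Phi,\nu)$-dissection of a curve
$\gamma$ with $\|\gamma-Q^*\|\le\nu$. Suppose that, for $a\le j\le b$, all
$\mu$-short arcs of $\D_j$ have span less than $\nu$. Then
\[
L(a,b):=\sum_{I}\Bigl|\gamma(I)-\sum_{I'\subseteq I}\gamma(I')\Bigr|\le\delta,
\]
where $I$ and $I'$ range over the $\mu$-long arcs of $\D_a$ and $\D_b$,
respectively.
\end{lemma}

\begin{proof}
Put $N=\lceil1/\mu\rceil$ and $\delta_1=\delta/(2N(2N+1))$. Let $Q^*$ and
$\varepsilon$ be given by Proposition~\ref{prop:rigid} for
$Q,N,\delta_1,\tau$. We shall require $\nu$ to be small in terms of these
data. Write $c=\Phi(N)+N$.

There are at most $N$ long arcs at any time, and during $[a,b]$ they include
all arcs of span at least $\nu$. So, by (D2), the sum of their chords has norm
at most $c\nu$. Similarly, by (D3), at each step in $[a,b]$ the chord of a
long arc is within $c\nu$ of the sum of the chords of its long children.

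Call a step \emph{regular} if each long arc has exactly one long child. The
long arcs at the times in $[a,b]$ form a forest under the relation of being a
child. Its leaves have disjoint interiors, so there are at most $N$ of them,
and hence fewer than $N$ nodes have two or more children. Therefore at most
$2N$ steps are irregular, and each of these satisfies $L(j,j+1)\le Nc\nu$.

Removing the irregular steps leaves at most $2N+1$ intervals. The chords of an
arc with respect to $\gamma$ and $Q^*$ differ by at most $2\nu$. So on each of
these intervals the long arcs form an $(N,(c+4N)\nu)$-motion along $Q^*$. If
$(c+4N)\nu\le\varepsilon$, then Proposition~\ref{prop:rigid} shows that the
value of $L$ on the interval is at most $N(\delta_1+4\nu)$.

The parent of a long arc is long, and so the triangle inequality gives
$L(a,b)\le L(a,j)+L(j,b)$ for $a\le j\le b$. Hence
\[
L(a,b)\le(2N+1)N(\delta_1+4\nu)+2N^2c\nu,
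\]
which is at most $\delta$ when $\nu$ is small enough.
\end{proof}

We can now construct $P$. Start with an admissible triangle $Q_{-1}^*$ that is
injective on $\T$. By compactness, there is $\delta_0>0$ such that every arc
with length in $[1/3,2/3]$ has span at least $2\delta_0$ with respect to
$Q_{-1}^*$. For $i=0,1,\dots,K+1$ in turn, we do the following.
\begin{enumerate}
\item[(i)] Apply Lemma~\ref{lem:sparse} to $Q_{i-1}^*$ with
$\eta=\delta_i/16$, to obtain $Q_i$, $\zeta_i$ and $\mu_i$. If $i>0$, take
$\mu_i$ so small that $\mu_i<\mu_{i-1}$ and $3\mu_i<\nu_{i-1}$.
\item[(ii)] If $i\le K$, apply Lemma~\ref{lem:long} to $Q_i$ with $\mu=\mu_i$
and $\delta=\delta_i/16$, to obtain $Q_i^*$ and $\nu_i$. Put
$\delta_{i+1}=\min\{\delta_i,\nu_i\}/4$.
\end{enumerate}
Let $P=Q_{K+1}$. Each polygon can be chosen arbitrarily close to its
predecessor, and so we can arrange that
\[
d(P,Q_{-1}^*)<\delta_0/2,\qquad d(P,Q_i)<\zeta_i,\qquad d(P,Q_i^*)<\nu_i/2
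\]
for all $i\ge0$ for which these expressions are defined.

It remains to choose $\omega$. Put $\eta=\delta_{K+1}/16$ and
$\theta_0=3\mu_{K+1}$. For $0\le l\le K$, let $N_l=\lceil4/\theta_l\rceil$, and
choose $\theta_{l+1}$ with $0<\theta_{l+1}<\theta_l$ and
\begin{equation}
\label{eq:theta}
2N_l(\Phi(N_l)+1)\,\theta_{l+1}\le\eta .
\end{equation}
Choose $\rho>0$ no greater than $\theta_{K+1}$, $\delta_0$, or any of the
numbers $\nu_i$ and $\delta_i\mu_i/32$. Finally, choose $\omega>0$ no greater
than $\rho/4$ or any of the numbers $\zeta_i\rho/2$, $\nu_i/2$ and $\mu_i/2$.

Suppose, for a contradiction, that $\|\gamma-P\|\le\omega$ and that
$\D_0,\dots,\D_n$ is a $(K,\Phi,\omega)$-dissection of $\gamma$. For every arc
$I$ we have $|\gamma(I)-P(I)|\le2\omega$, and $P$ has speed less than $2$. It
follows that $\mu_i$-short arcs have span less than $3\mu_i$. It also follows
that an arc of span at least $\theta_l$ has length at least $\theta_l/4$, so
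there are at most $N_l$ such arcs at any time.

Define $\bar\gamma(I)=\gamma(I)$ if $|\gamma(I)|\ge\rho$, and
$\bar\gamma(I)=0$ otherwise. By (D1), and since $2\omega\le\zeta_i\rho$, we may
apply Lemma~\ref{lem:sparse} with $v(I)=\gamma(I)$ to the arcs of $\D_j$ whose
spans lie in $[\rho,3\mu_i]$. So, for all $j$ and $0\le i\le K+1$,
\begin{equation}
\label{eq:sparse}
\sum_{I\in\D_j,\ |\gamma(I)|\le3\mu_i}|\bar\gamma(I)|\le\delta_i/16 .
\end{equation}

We measure the progress of the dissection between times $a\le b$ by
\[
\Delta(a,b)=\sum_{I\in\D_a}\Bigl|\bar\gamma(I)-
\sum_{I'\in\D_b,\ I'\subseteq I}\bar\gamma(I')\Bigr| .
\]
By (D0) and the triangle inequality, $\Delta(a,b)\le\Delta(a,j)+\Delta(j,b)$
for $a\le j\le b$. Also $\D_n$ is empty, and $\D_0$ contains an arc of span at
least $2\delta_0-\delta_0/2-2\omega\ge\delta_0$. So
\begin{equation}
\label{eq:start}
\Delta(0,n)\ge\delta_0 .
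\end{equation}

Next we show that little progress is made in any single step:
\begin{equation}
\label{eq:step}
\Delta(j,j+1)\le\delta_{K+1}/4\qquad(0\le j<n).
\end{equation}
By (D1), there is some $l$ with $0\le l\le K$ such that no arc of $\D_{j+1}$
has span in $[\theta_{l+1},\theta_l)$. For $I\in\D_j$, let $\Sigma(I)$ be the
sum of the chords of its children of span at least $\theta_l$. Using
\eqref{eq:sparse} with $i=K+1$ to account for the other children, we have
\[
\Delta(j,j+1)\le\eta+\sum_{I\in\D_j}|\bar\gamma(I)-\Sigma(I)| .
\]
At most $2N_l$ arcs $I\in\D_j$ have span at least $\theta_l$ or have a child
of span at least $\theta_l$. For each of these, (D3) with
$\theta=\theta_{l+1}$ gives
$|\bar\gamma(I)-\Sigma(I)|\le\Phi(N_l)\theta_{l+1}+\rho$. So, by
\eqref{eq:theta}, they contribute at most $\eta$ in total. The other arcs have
$\Sigma(I)=0$ and span less than $\theta_0$, so they contribute at most $\eta$
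by \eqref{eq:sparse}. Hence $\Delta(j,j+1)\le3\eta$, which proves
\eqref{eq:step}.

For $0\le i\le K$, say that a time $j$ is \emph{$i$-marked} if some arc of
$\D_j$ has span in the interval $(3\mu_{i+1},3\mu_i)$. The main step is the
following claim.
\begin{quote}
$(\dagger)$ If $0\le i\le K$ and $\Delta(a,b)\ge\delta_i$, then there is an
interval $[a',b']\subseteq[a,b]$, consisting of $i$-marked times, with
$\Delta(a',b')\ge\delta_{i+1}$.
\end{quote}

To prove it, call an arc \emph{intermediate} if it is $\mu_i$-short and has
span at least $\nu_i$. Suppose that there are no intermediate arcs at the
times in $[a,j]$. Since $\omega\le\nu_i$ and $\|\gamma-Q_i^*\|\le\nu_i$,
Lemma~\ref{lem:long} gives $L(a,j)\le\delta_i/16$, where $L$ is defined using
$\mu_i$. Replacing $\gamma$ by $\bar\gamma$ on the long arcs at times $a$ and
$j$ costs at most $2\rho/\mu_i\le\delta_i/16$. By \eqref{eq:sparse}, including
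the short arcs at those two times costs at most $\delta_i/8$. So
$\Delta(a,j)\le\delta_i/4$.

It follows that there is a first time $a'\in[a,b]$ at which some arc $I_0$ is
intermediate. If $a'>a$, then $\Delta(a,a'-1)\le\delta_i/4$. Hence, by
\eqref{eq:step}, and whether or not $a'>a$, we have
\[
\Delta(a',b)\ge\delta_i/2\ge\delta_{i+1}.
\]
All arcs contained in $I_0$ are $\mu_i$-short, and so have span less than
$3\mu_i$. If, at every time in $[a',b]$, some arc of the dissection contained
in $I_0$ has span greater than $3\mu_{i+1}$, then all of these times are
$i$-marked, and we take $b'=b$.

Otherwise, let $e$ be the first time in $[a',b]$ at which there is no such
arc. Then $e>a'$, because $\nu_i>3\mu_{i+1}$, and all times in $[a',e-1]$ are
$i$-marked. Consider the summand for $I_0$ in $\Delta(a',e)$. We have
$|\bar\gamma(I_0)|\ge\nu_i$, and so \eqref{eq:sparse}, with $i+1$ in place of
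$i$, gives $\Delta(a',e)\ge\nu_i-\delta_{i+1}/16$. Using \eqref{eq:step} and
$\nu_i\ge4\delta_{i+1}$, we obtain
\[
\Delta(a',e-1)\ge4\delta_{i+1}-\delta_{i+1}/16-\delta_{i+1}/4\ge\delta_{i+1}.
\]
So we may take $b'=e-1$, and $(\dagger)$ is proved.

Starting from \eqref{eq:start}, apply $(\dagger)$ for $i=0,1,\dots,K$ in turn.
The resulting intervals are nested and non-empty, and so some time $j$ is
$i$-marked for every $i$. The $K+1$ intervals $(3\mu_{i+1},3\mu_i)$ are
disjoint, and hence the arcs of $\D_j$ have at least $K+1$ different chords.
This contradicts (D1), and completes the proof of
Proposition~\ref{prop:polygon}.

\end{document}
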